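\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\begin{document}

\begin{center}
\textbf{\LARGE Graph manifold groups, weighted graphs\\[1mm] and measure equivalence classification}
\end{center}
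\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We classify the fundamental groups of non-geometric graph manifolds up to measure equivalence and up to orbit equivalence. The complete invariant is a finite weighted graph, which can be computed from the Euler characteristics of the Seifert pieces and the intersection numbers of their fibres. In particular, the groups of closed graph manifolds, which are all quasi-isometric, fall into infinitely many measure equivalence classes. We also prove that right-angled Artin groups defined by trees of diameter at least three are measure equivalent if and only if they are commensurable, and we determine when this happens.
\end{abstract}

\section*{Introduction and statement of main results}

Two countable groups are \emph{measure equivalent} if they admit commuting measure preserving actions on a measure space, each with a fundamental domain of finite measure. This is Gromov's measurable counterpart of quasi-isometry, and it is a basic problem to carry out both classifications for the standard families of groups. For Baumslag-Solitar groups, the measure equivalence classification was recently completed by Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW}. The answer matches the quasi-isometry classification: the non-amenable non-unimodular ones form a single class.

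This article treats the fundamental groups of \emph{graph manifolds}. Behrstock and Neumann \cite{BN08} proved that the groups of all closed non-geometric graph manifolds are quasi-isometric. They proved the same for the right-angled Artin groups defined by trees of diameter at least three, which are groups of graph manifolds with boundary. The $\ell^2$-Betti numbers of all these groups vanish. The measure equivalence classifications of right-angled Artin groups and graph products by Horbez and Huang \cite{HH22} and by Escalier and Horbez \cite{EH24} do not cover trees, whose leaves give rise to transvections. As far as we know, it was open whether non-geometric graph manifold groups form more than one measure equivalence class. We determine all the classes.

A \emph{graph manifold} will be a compact connected orientable $3$-manifold $M$ obtained by gluing Seifert manifolds $(M_v)_{v \in V}$ along at least one pair of boundary tori. We require that the base orbifold of $M_v$ has Euler characteristic $-\chi_v < 0$ and that the two fibres on each gluing torus are not isotopic. Every non-geometric graph manifold in the usual sense has a finite cover of this kind. The two sides of a gluing torus give two opposite oriented edges of a graph with vertex set $V$. For such an edge $e$, let $N_e \geq 1$ be the absolute intersection number of the two regular fibres. We put
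\begin{equation*}
  S(M)_{vw} = \frac{1}{\chi_v \chi_w} \sum_{e : v \to w} \frac{1}{N_e} .
\end{equation*}

A \emph{weighted graph} is a non-zero symmetric matrix $S$ with non-negative entries, indexed by a finite set $V$, whose non-zero entries define a connected graph. A weighted graph $\ol S$ on $\ol V$ is a \emph{quotient} of $S$ if there are a surjection $\pi : V \to \ol V$ and numbers $x_v > 0$ such that
\begin{equation*}
  \sum_{w \in \pi^{-1}(B)} x_w = 1
  \quad \text{and} \quad
  \sum_{w \in \pi^{-1}(B)} S_{vw} \, x_w = \ol S_{\pi(v) B}
  \quad \text{for all } v \in V,\ B \in \ol V .
\end{equation*}
We call $S$ \emph{reduced} if it has no quotient with fewer vertices. We will see that every $S$ has a unique reduced quotient $\rW(S)$, up to a bijection of the vertices, and that it can be found by linear programming. We write $\rW(M) = \rW(S(M))$.

\begin{thmstar} \label{thm:A}
Let $M$ and $M'$ be graph manifolds.
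\begin{enumerate}
\item There is a measure equivalence coupling of $\pi_1(M)$ with $\pi_1(M')$ of index $t$ if and only if $\rW(M) \cong t \, \rW(M')$. In particular, the two groups are measure equivalent if and only if $\rW(M)$ and $\rW(M')$ are proportional, and they are orbit equivalent if and only if $\rW(M) \cong \rW(M')$.
\item The weights of $\rW(M)$ are rational. Every reduced weighted graph with rational weights is proportional to the invariant of a closed graph manifold.
\item Let $N$ be a compact connected orientable irreducible $3$-manifold with empty or toral boundary. If $\pi_1(N)$ is measure equivalent to $\pi_1(M)$, then $N$ is finitely covered by a graph manifold.
\end{enumerate}
\end{thmstar}

For example, the path with three vertices and edge weights $1$ and $r > 1$ is reduced, as one sees by checking the four non-trivial partitions. So there are infinitely many measure equivalence classes of closed graph manifolds with three pieces. On the other hand, neither the Euler numbers of the pieces nor the presence of boundary affects the invariant. Theorem~\ref{thm:A} also shows that every self-coupling of $\pi_1(M)$ has index $1$.

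Let $\Delta$ be a finite tree of diameter at least three and $A(\Delta)$ its right-angled Artin group. Define a weighted graph $S(\Delta)$ on the vertices of $\Delta$ that are not leaves. Its entry at $(v,w)$ is $(\deg v - 1)^{-1} (\deg w - 1)^{-1}$ if $v$ and $w$ are adjacent, and $0$ otherwise.

\begin{thmstar} \label{thm:B}
For finite trees $\Delta$ and $\Delta'$ of diameter at least three, the following are equivalent.
\begin{itemize}
\item $A(\Delta)$ and $A(\Delta')$ are measure equivalent.
\item $A(\Delta)$ and $A(\Delta')$ have isomorphic subgroups of finite index.
\item $\rW(S(\Delta))$ and $\rW(S(\Delta'))$ are proportional.
\end{itemize}
\end{thmstar}

The closest earlier work is that of Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ19,CKZ21}. They showed that commensurability of two such groups forces a linear system to have a positive solution, and they classified trees of diameter four and paths up to commensurability. Our equation \eqref{eq:intertwine} is a measurable relative of their system. The numbers $1/N_e$ already occur in Neumann's work on commensurability of graph manifolds \cite{Ne97}. Our quotients are a variant of the equitable partitions behind Leighton's theorem \cite{Le82} and fractional isomorphism \cite{RSU94}, the difference being that the weights $x_v$ are free to vary.

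The first step in the rigidity part of Theorem~\ref{thm:A} parallels a step in the work of Houdayer and Raum \cite{HR13}, which builds on Kida's work \cite{Ki14}. They use an action on a tree to show that a stable orbit equivalence must preserve the subrelation given by a commensurated cyclic subgroup. They then extract an invariant from the index cocycle of that subrelation. For Baumslag-Solitar groups this needs an aperiodicity assumption, which cannot be removed by \cite{GPTTW}. In Section~\ref{sec:rigidity}, we show by a similar tree argument that every coupling preserves the Seifert pieces and their fibres. We then add up covolumes over the gluing tori, modulo the fibres. Each torus carries two fibres, so the same covolume gets computed in two ways. The resulting identity needs no ergodicity assumption.

In Section~\ref{sec:weighted}, we show that this identity produces a common quotient of the two weighted graphs. For a class of model groups, which we call flip groups, we show that a common quotient produces a common subgroup of finite index. In Section~\ref{sec:oe}, we show that every graph manifold group is virtually orbit equivalent to a flip group.

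\section{Preliminaries}

\subsection{Couplings}

All sets and maps are Borel, and null sets are ignored. A \emph{measurable embedding} of a countable group $G$ into a countable group $G'$ is a non-zero standard $\sigma$-finite measure space $(\Sigma, m)$ with commuting free measure preserving actions of $G$ on the left and $G'$ on the right. Both actions must have a fundamental domain, and the one for $G'$ must have finite measure. We write $m(G \bs \Sigma)$ and $m(\Sigma / G')$ for the measures of these domains. If both are finite, then $\Sigma$ is a \emph{coupling}, and its \emph{index} is $m(\Sigma/G') / m(G \bs \Sigma)$. Thus $\Sigma = G$ is a coupling of index $[G : G']$ when $G' \leq G$ has finite index.

We use the following standard facts (see \cite{Fu99,Ga05}). Couplings can be composed, and their indices multiply. Measure equivalent groups have an ergodic coupling. Two groups have orbit equivalent free ergodic probability measure preserving (pmp) actions if and only if they have an ergodic coupling of index $1$. Any orbit equivalence between free pmp actions gives a coupling of index $1$. A group that embeds measurably into an amenable group is amenable. Finally, by Gaboriau's theorem \cite{Ga02}, for $\chi, \chi' \geq 1$,
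\begin{equation} \label{eq:gaboriau}
  \text{every coupling of } \FF_{\chi + 1} \text{ with } \FF_{\chi' + 1} \text{ has index } \chi'/\chi .
\end{equation}

Let $G$ and $G'$ act on countable sets $I$ and $I'$, and let $\Sigma$ be a coupling. A map $\Phi$ from $\Sigma$ to the bijections $I' \to I$ is \emph{equivariant} if $\Phi(g \sigma h) = g \, \Phi(\sigma) \, h$. In the language of \cite[Section 3]{HR13}, such a map conjugates the index cocycles of the subrelations given by the stabilisers $G_i$ and $G'_{i'}$. Put
\begin{equation*}
  \Sigma_{i,i'} = \{\sigma \in \Sigma \mid \Phi(\sigma) i' = i\} .
\end{equation*}
This set is invariant under $G_i \times G'_{i'}$. Counting arguments like the next one are well known, see for instance \cite{Ki11,EH24}.

\begin{lemma} \label{lem:count}
For all $i \in I$ and $j' \in I'$, we have
\begin{equation*}
  m(\Sigma/G') = \sum_{i' \in G' \bs I'} m(\Sigma_{i,i'} / G'_{i'})
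  \quad \text{and} \quad
  m(G \bs \Sigma) = \sum_{j \in G \bs I} m(G_j \bs \Sigma_{j,j'}) ,
\end{equation*}
where the sums run over orbit representatives. In particular, $\Sigma_{i,i'}$ is either null or a coupling of $G_i$ with $G'_{i'}$.
\end{lemma}

\begin{proof}
The set of $\sigma$ with $\Phi(\sigma)^{-1} i \in G' i'$ is the disjoint union of the translates $\Sigma_{i,i'} h$, for $h \in G'_{i'} \bs G'$. This gives the first formula. The second is symmetric.
\end{proof}

\subsection{Finite covers of graph manifolds}

For an oriented edge $e$, we denote its origin, terminus and opposite by $o(e)$, $t(e)$ and $\ol e$.

\begin{lemma} \label{lem:cover}
If $\wt M \to M$ is a connected cover of degree $k$, then $S(M)$ is a quotient of $k \, S(\wt M)$.
\end{lemma}

\begin{proof}
Suppose that the piece $\wt v$ covers the piece $v$ with degree $d_{\wt v}$ on regular fibres and degree $b_{\wt v}$ on base orbifolds. Then $\chi_{\wt v} = b_{\wt v} \chi_v$, and the numbers $x_{\wt v} = d_{\wt v} b_{\wt v} / k$ add up to $1$ over $v$. If the torus $\wt e : \wt v \to \wt w$ covers $e : v \to w$ with degree $\delta_{\wt e}$, then $N_{\wt e} = d_{\wt v} d_{\wt w} N_e / \delta_{\wt e}$. For fixed $\wt v$ and $e$, the degrees $\delta_{\wt e}$ add up to $d_{\wt v} b_{\wt v}$. Hence
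\begin{equation*}
  \sum_{\wt w \mapsto w} k \, S(\wt M)_{\wt v \wt w} \, x_{\wt w}
  = \sum_{e : v \to w} \ \sum_{\wt e \mapsto e,\ o(\wt e) = \wt v} \frac{\delta_{\wt e}}{d_{\wt v} b_{\wt v} N_e \chi_v \chi_w}
  = S(M)_{vw} . \qedhere
\end{equation*}
\end{proof}

We call $M$ \emph{standard} if each piece is the product of a circle with an orientable surface of positive genus, and $N_e = 1$ for all $e$. The following is well known, compare \cite{LW97}.

\begin{lemma} \label{lem:standard}
Every graph manifold has a standard finite cover.
\end{lemma}

\begin{proof}
After passing to a finite cover, each piece is the product of a circle with an orientable surface \cite{KL98}. Let $f_v$ be the fibre of $M_v$, and $c_e$ the boundary curve of its base at the edge $e : v \to w$. In the group of this torus, $\langle f_v, f_w \rangle = \langle f_v, c_e^{N_e} \rangle$.

Cap off $c_e$ by a disc with a cone point of order $4 N_e$, and the remaining boundary curves by discs with cone points of order $4$. The resulting closed orbifold is hyperbolic, so it is finitely covered by a surface of genus at least two. Remove the preimages of the discs and multiply by the $4$-fold cover of the fibre. We obtain a cover of $M_v$ in which every torus over $e$ corresponds to the subgroup $\langle f_v^4, f_w^4 \rangle$. This subgroup is the same from both sides. Take enough copies of these covers that the total degree is the same over all pieces, glue them, and choose a component.
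\end{proof}

\subsection{Flip groups} \label{sec:flip}

Let $\cG$ be a finite connected graph with at least one edge. Loops and multiple edges are allowed. Let $\chi_v \geq 1$ be integers with $\chi_v + 1 \geq \deg v$. Let $F_v$ be a free group of rank $\chi_v + 1$, and choose distinct elements $x_e$ of a basis of $F_v$, one for each oriented edge $e$ with origin $v$. The \emph{flip group} $\Gamma = \Gamma(\cG, \chi)$ is the fundamental group of the graph of groups over $\cG$ with vertex groups $\langle f_v \rangle \times F_v$, where $f_v$ has infinite order. The edge $e : v \to w$ identifies $\langle f_v, x_e \rangle$ with $\langle f_w, x_{\ol e} \rangle$ by $f_v = x_{\ol e}$ and $x_e = f_w$. We associate with $\Gamma$ the weighted graph
\begin{equation*}
  S_{vw} = \frac{|\{e : v \to w\}|}{\chi_v \chi_w} .
\end{equation*}

Let $T$ be the Bass-Serre tree of $\Gamma$. For a vertex $u$ of $T$, denote by $Z_u \cong \ZZ$ the centre of its stabiliser $\Gamma_u$. The stabiliser of an edge $\eps$ is $Z_{o(\eps)} \times Z_{t(\eps)}$, which has infinite index in $\Gamma_{o(\eps)}$. The group $Z_u$ fixes all edges at $u$. The subgroups $\langle x_e \rangle$ form a malnormal family in $F_v$, so two distinct edges at $u$ have common stabiliser exactly $Z_u$. It follows that segments of length three have trivial stabiliser, and that
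\begin{equation} \label{eq:distance}
  \Gamma_u \cap \Gamma_{u_1} \text{ is infinite if and only if } d(u, u_1) \leq 2 .
\end{equation}

\section{Weighted graphs and commensurability of flip groups} \label{sec:weighted}

We call a matrix \emph{stochastic} if its entries are non-negative and each column adds up to $1$.

\begin{proposition} \label{prop:common-quotient}
Let $S$ and $S'$ be weighted graphs on $V$ and $V'$. Suppose that there are stochastic matrices $P = (P_{v'v})$ and $Q = (Q_{vv'})$ such that $P_{v'v} > 0$ if and only if $Q_{vv'} > 0$, and such that
\begin{equation*}
  Q\tr S = S' P .
\end{equation*}
Then $S$ and $S'$ have a common quotient.
\end{proposition}

\begin{proof}
Join $v \in V$ to $v' \in V'$ whenever $P_{v'v} > 0$, and let $\ol V$ be the set of components of the resulting bipartite graph. Each component meets both $V$ and $V'$. The stochastic matrix $QP$ is block diagonal, with an irreducible block on $B \cap V$ for each $B \in \ol V$. By the Perron-Frobenius theorem, $QP$ fixes a probability vector $x^B$ with support exactly $B \cap V$. Moreover, every vector fixed by $(QP)\tr$ is constant on each block.

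Transposing the hypothesis gives $SQ = P\tr S'$. Hence $SQP = P\tr S' P = (QP)\tr S$, and $S x^B$ is fixed by $(QP)\tr$. Let $\ol S_{CB}$ be its constant value on $C \cap V$. Then $\ol S_{CB} = (x^C)\tr S x^B$ is symmetric, and $\ol S$ is a quotient of $S$.

The probability vector $y^B = P x^B$ has support exactly $B \cap V'$, and $S' y^B = Q\tr S x^B$. The value of this last vector at $v' \in C$ is an average of values of $S x^B$ on $C \cap V$, so it equals $\ol S_{CB}$. Thus $\ol S$ is a quotient of $S'$ as well.
\end{proof}

\begin{corollary} \label{cor:reduction}
Every weighted graph $S$ has a reduced quotient $\rW(S)$, unique up to isomorphism. Every quotient of $S$ has the same reduced quotient. If $S$ is rational, then $\rW(S)$ is rational and the numbers $x_v$ can be chosen rational.
\end{corollary}

\begin{proof}
A quotient of a quotient is a quotient, so reduced quotients exist. Let $S_1$ and $S_2$ be two of them. For $i = 1, 2$, let $\Pi_i$ be the stochastic $0$-$1$ matrix of the surjection $V \to V_i$. Let $X_i$ be the stochastic matrix whose columns are the vectors $(x_v)$ on the fibres of this surjection. Then $S X_i = \Pi_i\tr S_i$. Put $P = \Pi_2 X_1$ and $Q = \Pi_1 X_2$. We have
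\begin{equation*}
  Q\tr S_1 = X_2\tr S X_1 = S_2 P ,
\end{equation*}
and an entry of $P$ or $Q$ is positive exactly when the two corresponding fibres meet. By Proposition~\ref{prop:common-quotient}, $S_1$ and $S_2$ have a common quotient. Being reduced, they are both isomorphic to it. The second assertion follows from uniqueness.

Suppose that $S$ is rational. For a given partition of $V$, the admissible vectors $(x_v)$ are described by rational linear equations and the inequalities $x_v > 0$. So there is a rational one as soon as there is one. Applied to the partition that defines $\rW(S)$, this gives a rational quotient with as many vertices as $\rW(S)$. That quotient is therefore isomorphic to $\rW(S)$.
\end{proof}

The proof also shows that $\rW(S)$ is computable, by solving one linear program for each partition of $V$. Note that $\rW(tS) = t \, \rW(S)$. Comparing largest entries shows that $\rW(S) \cong t \, \rW(S)$ forces $t = 1$.

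\begin{lemma} \label{lem:flip-cover}
Let $\Gamma(\cG, \chi)$ be a flip group and $p : \wt\cG \to \cG$ a morphism from a finite connected graph. Let $d_\omega \geq 2$ and $b_\omega \geq 1$ be integers attached to the vertices of $\wt\cG$. Suppose that for every vertex $\omega$ and every edge $e$ with origin $p(\omega)$,
\begin{equation} \label{eq:degrees}
  \sum_{o(\wt e) = \omega,\ p(\wt e) = e} d_{t(\wt e)} = b_\omega .
\end{equation}
Put $\wt\chi_\omega = b_\omega \chi_{p(\omega)}$. Then the flip group $\Gamma(\wt\cG, \wt\chi)$ is defined and is isomorphic to a finite index subgroup of $\Gamma(\cG, \chi)$.
\end{lemma}

\begin{proof}
Realise $\Gamma(\cG, \chi)$ by a graph of spaces $X$. Its vertex spaces are $S^1 \times R_v$, where $R_v$ is a rose with $\chi_v + 1$ petals. The tori $S^1 \times x_e$ and $S^1 \times x_{\ol e}$ are joined by a cylinder that exchanges the two factors.

Fix $\omega$ and put $v = p(\omega)$. By \eqref{eq:degrees}, there is a cover $R_\omega \to R_v$ of degree $b_\omega$ in which the preimage of each petal $x_e$ consists of circles $c_{\wt e}$ of degree $d_{t(\wt e)}$, one for each edge $\wt e$ over $e$ with origin $\omega$. We claim that $R_\omega$ can be chosen connected. This is clear if some petal is not among the $x_e$. Otherwise, consider the permutations of the $b_\omega$ sheets given by two petals. Their cycles are the vertices of a bipartite graph whose edges are the sheets. All cycles have length at least two, so this graph has no more vertices than edges. If it is disconnected, take an edge lying on a circuit and an edge in another component, and exchange their endpoints on one side. This preserves the cycle lengths and lowers the number of components. The claim follows.

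The circles $c_{\wt e}$ in $R_\omega$ are embedded and pairwise edge-disjoint. Removing one edge from each of them leaves a connected graph. Hence suitable conjugates of the $c_{\wt e}$ are part of a basis of $\pi_1(R_\omega)$, which is free of rank $\wt\chi_\omega + 1$.

Let $X_\omega$ be the product of the $d_\omega$-fold cover of $S^1$ with $R_\omega$. The torus $S^1 \times c_{\wt e}$ covers $S^1 \times x_e$ with degrees $(d_{o(\wt e)}, d_{t(\wt e)})$ on the two factors. So we can join the spaces $X_\omega$ along the edges of $\wt\cG$, again exchanging factors, and obtain a finite connected cover of $X$. Its fundamental group is $\Gamma(\wt\cG, \wt\chi)$.
\end{proof}

\begin{theorem} \label{thm:commensurable}
Let $\Gamma = \Gamma(\cG, \chi)$ and $\Gamma' = \Gamma(\cG', \chi')$ be flip groups with weighted graphs $S$ and $S'$. If $\rW(S)$ and $\rW(S')$ are proportional, then $\Gamma$ and $\Gamma'$ have isomorphic subgroups of finite index.
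\end{theorem}

\begin{proof}
Put $\ol S = \rW(S)$. By Corollary~\ref{cor:reduction}, there are quotient maps $(\pi, x)$ from $S$ to $\ol S$ and $(\pi', y)$ from $S'$ to $\lambda \ol S$, where $x$, $y$, $\ol S$ and $\lambda$ are rational. Let $J$ and $D$ be positive integers, to be chosen below, and put $K = \lambda J D$.

Define a graph $\wt\cG$ whose vertices are the pairs $\omega = (v, v')$ with $\pi(v) = \pi'(v')$. For vertices $(v, v')$ and $(w, w')$ and edges $e : v \to w$ and $e' : v' \to w'$, put
\begin{equation*}
  \mu(e, e') = \frac{J}{\ol S_{\pi(v)\pi(w)} \, \chi_v \chi_w \chi'_{v'} \chi'_{w'}} .
\end{equation*}
The denominator is positive, since $S_{vw} x_w > 0$. We join $(v, v')$ to $(w, w')$ by oriented edges $(e, e', i)$ for $1 \leq i \leq \mu(e, e')$, with opposites $(\ol e, \ol{e'}, i)$. Finally, put
\begin{equation*}
  d_\omega = D \chi_v y_{v'} , \qquad
  b_\omega = K / \chi_v , \qquad
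  d'_\omega = \lambda D \chi'_{v'} x_v , \qquad
  b'_\omega = K / \chi'_{v'} .
\end{equation*}
Choose $J$ and $D$ so that all these numbers are integers and $d_\omega, d'_\omega \geq 2$.

Fix $\omega = (v, v')$ and $e : v \to w$. For the projection $\wt\cG \to \cG$, the left side of \eqref{eq:degrees} equals
\begin{equation*}
  \frac{JD}{\ol S_{\pi(v)\pi(w)} \, \chi_v} \sum_{\pi'(w') = \pi(w)} S'_{v'w'} \, y_{w'}
  = \frac{\lambda J D}{\chi_v} = b_\omega .
\end{equation*}
The same computation shows that $d'$ and $b'$ satisfy \eqref{eq:degrees} for the projection $\wt\cG \to \cG'$. Replace $\wt\cG$ by one of its components. Since $b_\omega \chi_v = b'_\omega \chi'_{v'} = K$, Lemma~\ref{lem:flip-cover} embeds the flip group over $\wt\cG$ with constant label $K$ into both $\Gamma$ and $\Gamma'$, with finite index.
\end{proof}

\section{An orbit equivalence with flip groups} \label{sec:oe}

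The first lemma is a form of Gaboriau's theorem that the commutator is a measure free factor of $\FF_2$ \cite{Ga05}. We include a proof by the dual forest method of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}.

\begin{lemma} \label{lem:torus}
Let $\FF_2 = \langle a, b \rangle$ and $\gamma = a b a^{-1} b^{-1}$. There are a free pmp action $\FF_2 \curvearrowright (X, \mu)$ and a transformation $z$ of $X$ such that $\gamma$ and $z$ generate a free action of a free group of rank two with the same orbits.
\end{lemma}

\begin{proof}
Consider the Cayley complex of $\langle a, b, \gamma \mid \gamma = a b a^{-1} b^{-1} \rangle$. Its $2$-cells are indexed by $\FF_2$. Each edge labelled $a$ or $b$ lies on exactly two distinct cells, and occurs once on each. Joining cells across these edges, we obtain the Cayley tree of $\FF_2$ for the basis $\{aba^{-1}, abab^{-1}a^{-1}\}$. The wired spanning forest of this tree is invariant and mixing, and all its components are infinite and one-ended \cite[Sections 8 and 10]{BLPS}. Let $X$ be the product of this process with a Bernoulli shift, and $\cR$ the orbit relation. The action is free, and $\gamma$ is ergodic.

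Delete from the Cayley graph the edges crossed by the forest. We claim that the graph remains connected. A forest edge cuts off a finite set of cells from its component, and we argue by induction on the size of this set. Consider a deleted edge and the adjacent cell on the finite side. Every other deleted edge of this cell cuts off a smaller set. So the endpoints of our edge are connected by going around the rest of the cell. This proves the claim.

Each cell has exactly one forest edge pointing towards the end of its component. So the deleted edges have total measure $1$. Hence $\cR$ is generated by $\gamma$ and by restrictions $\theta_1$ and $\theta_2$ of $a$ and $b$ whose domains have total measure $1$. Choose a partition $X = X_1 \sqcup X_2$ such that $X_i$ has the measure of the domain of $\theta_i$. As $\gamma$ is ergodic, we can compose $\theta_i$ on both sides with partial isomorphisms that preserve the $\gamma$-orbits, so as to obtain an automorphism of $X_i$. Let $z$ be the union of these two automorphisms. Then $\{\gamma, z\}$ generates $\cR$ and has cost $2$. By \cite{Ga00}, the cost of $\cR$ is $2$, and a graphing that attains a finite cost is a treeing. So $\gamma$ and $z$ generate a free action of a free group of rank two.
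\end{proof}

The next lemma is standard, compare \cite{Ga05}.

\begin{lemma} \label{lem:amalgam}
Let $H$, $\widehat H$ and $K$ be countable groups with a common subgroup $C$. Suppose that $H$ and $\widehat H$ have free pmp actions on $X$ which have the same orbits and agree on $C$. Then $H *_C K$ and $\widehat H *_C K$ have free pmp actions with the same orbits.
\end{lemma}

\begin{proof}
For $h \in \widehat H$, define $c(h, x) \in H$ by $h x = c(h, x) x$. By freeness, $c(h, x) \in C$ if and only if $h \in C$, and in that case $c(h, x) = h$. By co-induction, there is a free pmp action of $H *_C K$ on a space $Y$ with an $H$-equivariant factor map $q : Y \to X$. The formula $h y = c(h, q(y)) y$ defines a pmp action of $\widehat H$ on $Y$. It extends the action of $C$ and has the same orbits as $H$. So $\widehat H *_C K$ acts on $Y$ with the same orbits as $H *_C K$. At each point, a reduced word in $\widehat H *_C K$ acts as a reduced word of the same length in $H *_C K$. Hence the action is free.
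\end{proof}

\begin{theorem} \label{thm:oe}
If $M$ is a standard graph manifold, then $\pi_1(M)$ has a coupling of index $1$ with a flip group whose weighted graph is $S(M)$.
\end{theorem}

\begin{proof}
The group $\pi_1(M)$ splits as a graph of groups along the gluing tori. Fix a vertex $v$, whose base surface has genus $g \geq 1$ and boundary loops $c_1, \dots, c_k$. The vertex group is $\langle f_v \rangle \times (\langle a, b \rangle * F_0)$, where $F_0$ is free on $a_2, b_2, \dots, a_g, b_g, c_1, \dots, c_{k-1}$. With $\gamma = [a, b]$, we have
\begin{equation} \label{eq:boundary}
  c_k^{-1} = \gamma \, [a_2, b_2] \dotsm [a_g, b_g] \, c_1 \dotsm c_{k-1} .
\end{equation}
All edge groups at $v$ lie in $\langle f_v \rangle \times (\langle \gamma \rangle * F_0)$. So the whole group has the form $H *_C K$, with $H = \langle f_v \rangle \times \langle a, b \rangle$ and $C = \langle f_v \rangle \times \langle \gamma \rangle$.

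Take the product of the actions in Lemma~\ref{lem:torus} with a free action of $\langle f_v \rangle$. By Lemma~\ref{lem:amalgam}, we may replace $H$ by $\langle f_v \rangle \times \langle \gamma, z \rangle$, up to a coupling of index $1$. The vertex group becomes $\langle f_v \rangle \times (\langle \gamma, z \rangle * F_0)$. The free factor still has rank $\chi_v + 1$, and by \eqref{eq:boundary} it now has a basis containing all of $c_1, \dots, c_k$.

Do this at every vertex in turn. Let $e : v \to w$ be the edge at $c_i$. Since $N_e = 1$, the fibre $f_w$ is identified with an element $x_e = f_v^j c_i^{\pm 1}$. Replacing each such $c_i$ by $x_e$ in the basis gives another free complement $F_v$ of $\langle f_v \rangle$. With these complements, the graph of groups is that of $\Gamma(\cG, \chi)$, where $\cG$ is the graph of $M$.
\end{proof}

\section{A measure equivalence rigidity theorem for flip groups} \label{sec:rigidity}

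Let $G$ act without inversions on a countable tree $T$. Every non-empty bounded set of vertices has a \emph{centre}, which is a vertex depending $G$-equivariantly on the set. Indeed, take the circumcentre, and if it is the midpoint of an edge, take the origin of that edge for a fixed $G$-invariant orientation. If $G$ acts on $\Sigma$ on the right, we call a map $\vphi$ from $\Sigma$ to a $G$-space \emph{equivariant} if $\vphi(\sigma g) = g^{-1} \vphi(\sigma)$.

\subsection{Recovering the pieces and their fibres}

Part (1) of the next lemma is a version of \cite[Theorem 4.1]{HR13} in which only the edge stabilisers are assumed amenable. The argument goes back to Adams \cite{Ad94} and Kida \cite{Ki14}.

\begin{lemma} \label{lem:adams}
Let $H = Z \times F$, where $Z \cong \ZZ$ and $F$ is non-amenable. Let $\Sigma$ be a measurable embedding of $H$ into a group $G$ that acts without inversions on a countable tree $T$, with amenable edge stabilisers.
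\begin{enumerate}
\item There is a $Z$-invariant equivariant map $\Sigma \to V(T)$.
\item The values of any two such maps have infinite common stabiliser almost everywhere.
\item If segments of length three have trivial stabiliser, then there is a unique $H$-invariant equivariant map $\Sigma \to V(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By exhaustion, there is a largest $Z \times G$-invariant subset of $\Sigma$ on which such a map exists. It is $H$-invariant, because $Z$ is central. Suppose that its complement $\Sigma_1$ is not null.

Identify each point of $\ol T = V(T) \sqcup \partial T$ with the orientation of the edges that points towards it. This makes $\ol T$ a compact metrisable $G$-space. Since $Z$ is amenable, there is a $Z$-invariant equivariant map $\nu_0 : \Sigma_1 \to \mathrm{Prob}(\ol T)$. Put $\nu(\sigma) = \sum_{h \in H} c_h \, \nu_0(h \sigma)$, where the $c_h > 0$ add up to $1$. Then $\nu$ is $Z$-invariant and equivariant, and the measure class of $\nu(\sigma)$ is $H$-invariant.

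Suppose that $\nu(\sigma)$ is not carried by at most two ends. Then it canonically determines a non-zero finite measure on $V(T)$. This is its restriction to $V(T)$ if that is non-zero. Otherwise it is the image under the median map of $\nu(\sigma)^{\otimes 3}$, restricted to triples of distinct ends. The atoms of largest mass have a centre. By the definition of $\Sigma_1$, this can only happen on a null set. So the atoms of $\nu(\sigma)$ form a set $\xi(\sigma)$ of one or two ends, and $\xi$ is $H$-invariant and equivariant.

Choose any equivariant map $\alpha : \Sigma_1 \to V(T)$. Let $p_n(\sigma)$ be the uniform measure on the first $n$ edges of the ray from $\alpha(\sigma)$ to an end, averaged over the ends in $\xi(\sigma)$. Two rays to the same end eventually coincide, so $\|p_n(h\sigma) - p_n(\sigma)\|_1 \to 0$ for all $h \in H$ and almost all $\sigma$. Hence the maps $\sqrt{p_n}$ are almost invariant vectors for the representation of $H$ induced from $\ell^2(E(T))$ through $\Sigma_1$. Edge stabilisers are amenable, so $\ell^2(E(T))$ is weakly contained in $\ell^2(G)$. The induced representation is therefore weakly contained in $L^2(\Sigma_1)$, which is a multiple of the regular representation of $H$. This contradicts the non-amenability of $H$.

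(2) Let $\vphi_1$ and $\vphi_2$ be two such maps. The set $\{\vphi_1 = u_1,\ \vphi_2 = u_2\}$ is $Z$-invariant and has finite covolume under $G_{u_1} \cap G_{u_2}$. If this group is finite, then the set has finite measure. It is then null, since $Z$ is infinite and has a fundamental domain.

(3) Let $\vphi$ be as in (1). By (2), the set $\{\vphi(h \sigma) \mid h \in H\}$ has diameter at most two. Its centre defines an $H$-invariant equivariant map. Suppose that two such maps take values $u_1 \neq u_2$ on a non-null set. That set is a measurable embedding of $H$ into the amenable group $G_{u_1} \cap G_{u_2}$, which is impossible.
\end{proof}

\begin{proposition} \label{prop:tree}
Let $\Sigma$ be a coupling of flip groups $\Gamma$ and $\Gamma'$, with Bass-Serre trees $T$ and $T'$. There is an equivariant map $\Phi$ from $\Sigma$ to the tree isomorphisms $T' \to T$.
\end{proposition}

\begin{proof}
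For $u \in V(T)$, Lemma~\ref{lem:adams} gives a unique $\Gamma_u$-invariant equivariant map $\vphi_u : \Sigma \to V(T')$. By uniqueness, $\vphi_{gu}(g \sigma) = \vphi_u(\sigma)$ for $g \in \Gamma$. Symmetrically, for $u' \in V(T')$ we obtain a $\Gamma'_{u'}$-invariant map $\psi_{u'} : \Sigma \to V(T)$ with $\psi_{u'}(g \sigma h) = g \, \psi_{hu'}(\sigma)$.

The set $Y = \{\vphi_u = u'\}$ is $\Gamma_u \times \Gamma'_{u'}$-invariant, and $Y / \Gamma'_{u'}$ has finite measure. The map $\psi_{u'}$ pushes this measure to a finite $\Gamma_u$-invariant measure on $V(T)$. The only finite $\Gamma_u$-orbit in $V(T)$ is $\{u\}$, so $\psi_{u'} = u$ on $Y$. By symmetry, $\Phi(\sigma) : u' \mapsto \psi_{u'}(\sigma)$ is a bijection with inverse $u \mapsto \vphi_u(\sigma)$. The map $\Phi$ is equivariant.

A finite group has no coupling with an infinite one. So Lemma~\ref{lem:count}, applied to pairs of vertices, and \eqref{eq:distance} show that $\Phi(\sigma)$ and its inverse preserve the relation $d \leq 2$. This relation determines the tree structure. Indeed, the maximal sets of diameter at most two are the balls of radius one. Two such balls meet in exactly two points if and only if their centres are adjacent, and the two points are then the centres. Hence $\Phi(\sigma)$ is a tree isomorphism.
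\end{proof}

The next proposition divides a coupling by the fibre on one side only.

\begin{proposition} \label{prop:fibre}
Let $Y$ be a coupling of $H = Z \times F$ with $H' = Z' \times F'$. Here $Z \cong Z' \cong \ZZ$, and $F$ and $F'$ are free of ranks $\chi + 1 \geq 2$ and $\chi' + 1 \geq 2$. Then $Z \bs Y$ is a coupling of $F$ with $F'$, and
\begin{equation*}
  m\bigl( (Z \bs Y) / F' \bigr) = \frac{\chi'}{\chi} \, m(H \bs Y) .
\end{equation*}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:adams}(1) to the action of $H'$ on the Cayley tree of $F'$, and let $D$ be the preimage of the base vertex. Then $D$ is $Z \times Z'$-invariant, $Y = \bigsqcup_{h \in F'} D h$, and $m(D / Z') = m(Y / H') < \infty$. Symmetrically, there is a $Z \times Z'$-invariant set $D'$ with $Y = \bigsqcup_{g \in F} g D'$ and $m(Z \bs D') < \infty$.

On the $\sigma$-algebra of $Z \times Z'$-invariant sets, consider the measures $m_l(A) = m(Z \bs A)$ and $m_r(A) = m(A / Z')$. They are $\sigma$-finite by the previous paragraph. They have the same null sets and are invariant under $H \times H'$. So $\rho = dm_l / dm_r$ is finite and $H \times H'$-invariant. Put $Y_n = \{\rho \leq n\}$.

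The set $Z \bs (D \cap Y_n)$ is a fundamental domain for $F'$ on $Z \bs Y_n$, of measure at most $n \, m_r(D) < \infty$. The group $F$ has a fundamental domain of measure $m(H \bs Y_n)$. So $Z \bs Y_n$ is null or a coupling of $F$ with $F'$, and \eqref{eq:gaboriau} gives
\begin{equation*}
  m_l(D \cap Y_n) = \frac{\chi'}{\chi} \, m(H \bs Y_n) .
\end{equation*}
Now let $n$ tend to infinity.
\end{proof}

\subsection{The intertwining equation}

\begin{theorem} \label{thm:rigidity}
Let $\Gamma = \Gamma(\cG, \chi)$ and $\Gamma' = \Gamma(\cG', \chi')$ be flip groups with weighted graphs $S$ and $S'$. If $\Sigma$ is a coupling of $\Gamma$ with $\Gamma'$ of index $t$, then $\rW(S) \cong t \, \rW(S')$.
\end{theorem}

\begin{proof}
Take $\Phi$ as in Proposition~\ref{prop:tree}. For vertices $v$ of $\cG$ and $v'$ of $\cG'$, choose lifts $u$ and $u'$ to the trees and put
\begin{equation*}
  l(v, v') = m(\Gamma_u \bs \Sigma_{u,u'})
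  \quad \text{and} \quad
  r(v, v') = m(\Sigma_{u,u'} / \Gamma'_{u'}) .
\end{equation*}
These numbers do not depend on the lifts, and they vanish for the same pairs $(v, v')$. By Lemma~\ref{lem:count}, the matrices
\begin{equation*}
  Q_{vv'} = \frac{l(v, v')}{m(\Gamma \bs \Sigma)}
  \quad \text{and} \quad
  P_{v'v} = \frac{r(v, v')}{m(\Sigma / \Gamma')}
\end{equation*}
are stochastic.

For oriented edges $e$ of $\cG$ and $e'$ of $\cG'$, choose lifts $\eps$ and $\eps'$. Let $n(e, e')$ be the covolume of $\Sigma_{\eps,\eps'}$ under the group
\begin{equation*}
  Z_{o(\eps)} \times Z_{t(\eps')} ,
\end{equation*}
where the first factor lies in $\Gamma$ and the second in $\Gamma'$. A fundamental domain for this group exists by Proposition~\ref{prop:fibre}. Indeed, after a translation, $Z_{t(\eps')} = \langle x_{e'} \rangle$ lies in the free factor of $\Gamma'_{o(\eps')}$. Again, $n(e, e')$ does not depend on the lifts.

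We first compute from the origins of the edges. Fix $v$ and $v'$, and take the lifts $u$ and $u'$ with stabilisers $\langle f_v \rangle \times F_v$ and $\langle f_{v'} \rangle \times F_{v'}$. The edges with origin $u'$ form the $F_{v'}$-set $\bigsqcup_{o(e') = v'} F_{v'} / \langle x_{e'} \rangle$. Since $Z_u$ fixes all edges at $u$, the map $\Phi$ induces an equivariant map from $Z_u \bs \Sigma_{u,u'}$ to the bijections between the edges at $u'$ and the edges at $u$. By Proposition~\ref{prop:fibre} and Lemma~\ref{lem:count}, every edge $e$ with origin $v$ satisfies
\begin{equation} \label{eq:origin}
  \sum_{o(e') = v'} n(e, e') = \frac{\chi'_{v'}}{\chi_v} \, l(v, v') .
\end{equation}
This also holds when $\Sigma_{u,u'}$ is null.

Next we compute from the termini. Reversing both edges does not change the set $\Sigma_{\eps,\eps'}$, and the group above equals $Z_{t(\ol\eps)} \times Z_{o(\ol{\eps'})}$. So the same argument applies, with the roles of $\Gamma$ and $\Gamma'$ exchanged. For all vertices $w$ and $w'$, and every edge $e'$ with terminus $w'$, it gives
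\begin{equation} \label{eq:terminus}
  \sum_{t(e) = w} n(e, e') = \frac{\chi_w}{\chi'_{w'}} \, r(w, w') .
\end{equation}

Now fix $v'$ and $w$. Add up $n(e, e')$ over all $e$ with terminus $w$ and all $e'$ with origin $v'$, and divide by $\chi_w \chi'_{v'}$. Evaluating the sum by \eqref{eq:origin} and by \eqref{eq:terminus}, we find
\begin{equation*}
  \sum_v l(v, v') \, S_{vw} = \sum_{w'} S'_{v'w'} \, r(w, w') .
\end{equation*}
In matrix form, this reads
\begin{equation} \label{eq:intertwine}
  Q\tr S = t \, S' P .
\end{equation}
By Proposition~\ref{prop:common-quotient}, $S$ and $t S'$ have a common quotient. Corollary~\ref{cor:reduction} then gives $\rW(S) \cong t \, \rW(S')$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(1) By Lemma~\ref{lem:standard}, there are standard covers of $M$ and $M'$, of degrees $k$ and $k'$. Let $\Gamma$ and $\Gamma'$ be the flip groups that Theorem~\ref{thm:oe} associates with these covers, and let $S$ and $S'$ be their weighted graphs. Lemma~\ref{lem:cover} and Corollary~\ref{cor:reduction} give $\rW(M) \cong k \, \rW(S)$ and $\rW(M') \cong k' \, \rW(S')$.

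A coupling of $\pi_1(M)$ with $\pi_1(M')$ of index $t$ yields a coupling of $\Gamma$ with $\Gamma'$ of index $t k' / k$. By Theorem~\ref{thm:rigidity}, $\rW(M) \cong t \, \rW(M')$.

Conversely, suppose that $\rW(M) \cong t \, \rW(M')$. By Theorem~\ref{thm:commensurable}, $\Gamma$ and $\Gamma'$ are commensurable. So $\pi_1(M)$ and $\pi_1(M')$ have an ergodic coupling, of some index $t_0$. By the previous paragraph $t_0 \rW(M') \cong t \, \rW(M')$, hence $t_0 = t$. The case $t = 1$ gives the statement on orbit equivalence.

(2) Rationality is part of Corollary~\ref{cor:reduction}. Let $S$ be a rational reduced weighted graph. Choose $J > 0$ such that all $J S_{vw}$ are even integers, and form a graph with $J S_{vw}$ oriented edges from $v$ to $w$. All its degrees are even. So for a large even integer $K$ and every $v$, there is an orientable surface with Euler characteristic $-K$ and $\deg v$ boundary components. Multiply these surfaces by a circle and glue along the edges, exchanging fibres and boundary curves. The result is a closed graph manifold with weighted graph $(J / K^2) \, S$.

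(3) Put $G = \pi_1(N)$. By the above, $G$ has a coupling $\Sigma$ with a flip group $\Gamma$, whose tree we denote by $T$. In particular, $G$ is not amenable. By geometrisation (see \cite{AFW}), we only need to exclude the cases where $N$ is Seifert fibred or has a hyperbolic piece.

If $N$ is Seifert fibred, then $G$ is measure equivalent to $H = \ZZ \times \FF_2$. Lemma~\ref{lem:adams}(3), applied to a coupling of $H$ with $\Gamma$, gives an $H$-invariant equivariant map to $V(T)$. This yields a non-zero finite $\Gamma$-invariant measure on $V(T)$, which is absurd.

For the remaining case we use a theorem of Sako \cite{Sa09}: Ozawa's class $\mathcal S$ passes to measurably embedded groups. This class contains the groups of finite volume hyperbolic $3$-manifolds, and it does not contain any group $\Gamma_u$. So no $\Gamma_u$ embeds measurably into the group of such a manifold. In particular, $N$ is not hyperbolic.

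Suppose that $N$ has a hyperbolic piece. Cut $N$ along the JSJ tori that bound a hyperbolic piece, and let $T_N$ be the Bass-Serre tree of this splitting. Every edge has a hyperbolic endpoint, and two distinct edges at a hyperbolic vertex have trivial common stabiliser. Hence segments of length three have trivial stabiliser, and so does every pair of distinct non-hyperbolic vertices.

Lemma~\ref{lem:adams}(3) gives $\Gamma_u$-invariant equivariant maps $\vphi_u : \Sigma \to V(T_N)$, and $\vphi_{gu}(g \sigma) = \vphi_u(\sigma)$ by uniqueness. By Sako's theorem, their values are non-hyperbolic vertices. If $u$ and $u_1$ are adjacent, then $\vphi_u$ and $\vphi_{u_1}$ are both $Z_u$-invariant, so they agree by Lemma~\ref{lem:adams}(2). Thus $\vphi_u$ does not depend on $u$ and is $\Gamma$-invariant. It yields a non-zero finite $G$-invariant measure on $V(T_N)$. This is impossible, because the splitting is non-trivial.
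\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\cG$ be the subtree of $\Delta$ spanned by the vertices that are not leaves. The group $A(\Delta)$ is the amalgam over $\cG$ of the subgroups generated by the stars of these vertices. The star of $v$ generates $\langle v \rangle \times \FF_{\deg v}$, where the degree is taken in $\Delta$, and the edge $\{v, w\}$ has group $\langle v, w \rangle$. So $A(\Delta)$ is the flip group $\Gamma(\cG, \chi)$ with $\chi_v = \deg v - 1$, and its weighted graph is $S(\Delta)$. The first condition implies the third by Theorem~\ref{thm:rigidity}. The third implies the second by Theorem~\ref{thm:commensurable}, and the second clearly implies the first.
\end{proof}

\end{document}
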